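\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
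\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\tr}{tr}

\title{Universality of representation zeta functions of congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small
Representation zeta functions of principal congruence subgroups of $p$-adic
Lie groups are given by formulae that involve counting points of varieties over
finite fields. For the special linear groups treated so far, the varieties can be
dispensed with. We prove that in large rank every variety is needed: given a
scheme $X$ of finite type over $\ZZ$, for all large $n$, any such formula for
$\SL_n$ involves all Frobenius eigenvalues of $X$, up to powers of $p$.
In particular, for large $n$, the representation zeta functions of the principal
congruence subgroups of $\SL_n(\ZZ_p)$ are not finitely uniform. Indeed, a single
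rational function in $p$ and $p^{-s}$ can describe them only on a set of primes
of density zero.
\end{abstract}

\section{Introduction}

\paragraph{Counting representations of $p$-adic groups.}
For a profinite group $G$, write $r_d(G)$ for the number of isomorphism classes
of continuous irreducible complex representations of dimension~$d$.
When these numbers are finite and grow at most polynomially, they are encoded in
the Dirichlet series $\zeta_G(s)=\sum_d r_d(G)d^{-s}$.
The basic examples are the principal congruence subgroups
\[
\SL_n^1(\fo)=\ker\bigl(\SL_n(\fo)\to\SL_n(k)\bigr).
\]
Here and throughout, $p$ is an odd prime, $\fo$ is the valuation ring of a finite
unramified extension $K$ of $\QQ_p$, and $k=\fo/p\fo$ has $q$ elements.
The zeta functions of these groups are rational in $q^{-s}$ \cite{JZ06,AKOV13}.
They are a main tool in the study of the representation growth of arithmetic
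groups such as $\SL_n(\ZZ)$; see \cite{LL08,AKOV13}.

\paragraph{Formulae of Denef type.}
By work of Avni, Klopsch, Onn, and Voll \cite[\S 4]{AKOV13}, for each $n$ there
are finitely many schemes $V_i$ of finite type over $\ZZ$ and rational functions
$W_i\in\QQ(T,Y)$ such that
\begin{equation}\label{eq:denef}
\zeta_{\SL_n^1(\fo)}(s)=\sum_i \#V_i(k)\cdot W_i(q,q^{-s})
\end{equation}
for almost all $p$ and all $\fo$. Similar formulae hold for every perfect Lie
algebra, and for the enumeration of twist-isoclasses of representations of
unipotent groups \cite{Vol10,SV14}. Rossmann \cite[\S 3]{Ros16} built topological
representation zeta functions on them, by passing from $\#V_i(k)$ to Euler
characteristics.

The $V_i$ come from a principalisation of ideals, a process which gives no
indication of which varieties are really needed. One says that the functions
$\zeta_{\SL^1_n(\ZZ_p)}(s)$ are \emph{uniform} if they are of the form
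$W(p,p^{-s})$ for one rational function $W$ and almost all $p$. They are
\emph{finitely uniform} if finitely many rational functions suffice.

\paragraph{Previous work on uniformity.}
Explicit computations show uniformity for $n=2,3$ \cite{AKOV12,AKOV13} and for
$n=4$ \cite{Zor17}. For instance,
$\zeta_{\SL_2^1(\fo)}(s)=q^3(1-q^{-2-s})/(1-q^{1-s})$.
For the finite groups $\GL_n(\fo/p^\ell\fo)$, which we do not consider here, the
expectation of polynomial dependence on $q$ was formulated by Onn \cite{Onn08}.

In the opposite direction, du~Sautoy \cite{dS01} built an elliptic curve into the
presentation of a nilpotent group, and Snocken \cite{Sno} showed that the curve
appears in its representation zeta functions. More recently, non-uniformity has
been established for ideals of free nilpotent Lie rings \cite{dSL26} and for
subrings of $\ZZ^{10}$ \cite{Sub26}. We know of no earlier example of a simple
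Lie algebra whose representation zeta functions fail to be finitely uniform.

\paragraph{The varieties attached to $\fsl_n$.}
If $X$ is a scheme of finite type over $\ZZ$, then by \cite{Dwo60} there is a
unique finite expression $\#X(\FF_{p^f})=\sum c_\omega\omega^f$, valid for all
$f\ge1$, with non-zero $c_\omega$ and $\omega$. We call these $\omega$ the
\emph{Frobenius eigenvalues} of $X$ at $p$. Our main result says that all of them
occur in \eqref{eq:denef}.

\begin{thm}\label{thm:main}
Let $X$ be a scheme of finite type over $\ZZ$. The following hold for all
sufficiently large $n$.
\begin{enumerate}
\item Suppose that $\zeta_{\SL_n^1(\ZZ_p)}(s)=W(p,p^{-s})$ for some
$W\in\QQ(T,Y)$ and all $p$ in an infinite set $\mathcal P$ of primes. Then
$\#X(\FF_p)$ is given by a polynomial in $p$ for almost all $p\in\mathcal P$.
\item Let $p\nmid 2n$. Suppose that a formula \eqref{eq:denef} holds for all
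unramified extensions $\fo$ of $\ZZ_p$. Then every Frobenius eigenvalue of $X$ at
$p$ has the form $p^j\omega$, where $j\in\ZZ$ and $\omega$ is $1$ or a Frobenius
eigenvalue at $p$ of some $V_i$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For all sufficiently large $n$ and every $W\in\QQ(T,Y)$, the primes $p$ with
$\zeta_{\SL_n^1(\ZZ_p)}(s)=W(p,p^{-s})$ have density zero. In particular, these
zeta functions are not finitely uniform.
\end{cor}

Thus, for large $n$, the topological zeta function of $\fsl_n$ from
\cite[\S 3.3]{Ros16} is not the limit of a single $p$-adic rational function.
The bounds on $n$ in our proof are enormous, and we do not try to estimate them.

\paragraph{Method.}
It is not hard to locate complicated varieties inside the loci counted by
\eqref{eq:denef}. The difficulty is to prove that they do not cancel. There is no
presentation to design, and a coefficient of the zeta function depends on just
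two integers: $n$ and a dimension.

In \S\ref{s:local}, we write each coefficient as a sum over the objects of a
Krull--Schmidt category, weighted by automorphisms as in Hua's formula
\cite{Hua00}. The weight of an object has a pole at $m$th roots of unity if some
summand occurs $m$ times. In \S\ref{s:rounding}, we show how to separate such
terms from the others without knowing anything further about the latter.
A repeated summand then serves as a probe, whose distance from the rest of the
object can be read off. We obtain probes of rank one in \S\ref{s:one} and use
them to obtain probes of rank two in \S\ref{s:two}. The latter detect incidences
in a projective plane, and \S\ref{s:config} concludes with von Staudt's
constructions. This last step is the familiar one from Mn\"ev's universality
theorem \cite{Mne88}. The overall strategy, enlarging a space of counting
functions until it contains all point counts, follows Belkale and
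Brosnan~\cite{BB03}. Some open problems are collected in \S\ref{s:questions}.

\section{Local representation zeta functions}\label{s:local}

We set up the category in which we work and recall the orbit method.

\subsection{Matrices with poles}

An \emph{object} is a pair $M=(L,x)$, where $L$ is a free $\fo$-module of finite
rank $\rk M$ and $x\in\End(L)\otimes K/\fo$. We also write $x$ for a
representative in $\End(L\otimes K)$. The \emph{level} of $x$ is the least
$l\ge0$ with $p^lx=0$ in $\End(L)\otimes K/\fo$. A morphism from $M$ to
$M'=(L',x')$ is a map $a\in\Hom(L,L')$ with $x'a=ax$ in
$\Hom(L,L')\otimes K/\fo$. Objects of rank one are identified with elements of
$K/\fo$. Adding a scalar to $x$ is called \emph{twisting}.

Define the \emph{distance}
\[
\delta(M,M')=\operatorname{length}_\fo\bigl(\Hom(L,L')/\Hom(M,M')\bigr).
\]
It is symmetric, because $\Hom(M,M')$ and $\Hom(M',M)$ are the two kernels of the
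pairing $(a,b)\mapsto\tr(x'ab)-\tr(xba)\in K/\fo$. It is additive in each
argument and invariant under simultaneous twisting. It is at most
$l\cdot\rk M\cdot\rk M'$ if $x$ and $x'$ have level at most $l$.
For $\beta\in K/\fo$, the number $\delta(\beta,M)$ is the length of
$((x-\beta)L+L)/L$, and so is at least the level of $x-\beta$.
Note that $\delta(M,M)$ is usually not zero.

The rings $\End(M)$ are $\fo$-orders and idempotents split, so the
Krull--Schmidt theorem holds. Write $M\cong\bigoplus Q^{\mu_Q}$ with pairwise
non-isomorphic indecomposable $Q$. Let $d_Q$ be the degree over $k$ of the
residue field of the local ring $\End(Q)$. The proportion of units in $\End(M)$
is
\[
\kappa(M)=\prod_Q\prod_{i=1}^{\mu_Q}(1-q^{-id_Q}).
\]
Put $\kappa_m=\prod_{i=1}^m(1-q^{-i})$. If $\rk M=n$, then the orbit--stabiliser
theorem gives
\begin{equation}\label{eq:orbit}
\#\{x\in\Mat_n(K/\fo):(\fo^n,x)\cong M\}=q^{\delta(M,M)}\kappa_n/\kappa(M).
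\end{equation}
Sums over objects are always taken over isomorphism classes.

\begin{lemma}\label{lem:field}
Let $Q$ be indecomposable and $d=d_Q$. Then $d$ divides $\rk Q$. If $\rk Q=d$,
then $\delta(Q,Q)\ge d^2-d$.
\end{lemma}
\begin{proof}
Let $Q=(L,x)$ and let $\bar E$ be the image of $\End(Q)$ in $\End(L/pL)$.
Every composition factor of the $\bar E$-module $L/pL$ has dimension $d$.
If $\rk Q=d$, then this module is simple and faithful, so $\dim\bar E=d$.
Finally, $\delta(Q,Q)$ is at least the codimension of $\bar E$.
\end{proof}

\subsection{The orbit method}

Let $p\nmid2n$. After identifying $\fsl_n(\fo)$ with its dual by means of the
trace form, \cite[Prop.~3.1]{AKOV13} states that
\begin{equation}\label{eq:kirillov}
\zeta_{\SL_n^1(\fo)}(s)=q^{n^2-1}\sum_{x\in\fsl_n(\fo)\otimes K/\fo}
\bigl|[x,\fsl_n(\fo)]\bigr|^{-(s+2)/2}.
\end{equation}
Define $A(n,e)=\sum\kappa(M)^{-1}$, where $M$ runs over the objects of rank $n$
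and trace zero with $\delta(M,M)=e$. This is a finite sum, since such an $M$ has
level at most $e$. As $p\nmid n$, every object of rank $n$ has exactly one twist
of trace zero, so $A(n,e)$ is also a sum over objects up to twisting.
By \eqref{eq:orbit} and \eqref{eq:kirillov},
\begin{equation}\label{eq:A}
\zeta_{\SL_n^1(\fo)}(s)=q^{n^2-1}\kappa_n\sum_{e\ge0}A(n,e)\,q^{-es/2}.
\end{equation}

\begin{rem}
Up to a power of $q$, formula \eqref{eq:kirillov} also describes the deeper
principal congruence subgroups. Moreover, by \cite[Prop.~2.9]{SV14}, for almost
all $p$ the sum in \eqref{eq:kirillov}, with $s+2$ replaced by $s$, enumerates
the twist-isoclasses of the unipotent group with Lie algebra
$\fsl_n\otimes t\QQ[t]/(t^3)$. Hence Corollary~\ref{cor:main} applies to all of
these groups as well.
\end{rem}

\section{Rounding}\label{s:rounding}

In this section, we reduce both parts of Theorem~\ref{thm:main} to a single
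statement and prove the lemma by which we isolate terms.

\subsection{Test spaces}

We consider rational-valued functions of $\fo$ which are defined whenever $q$ is
sufficiently large. Fix a sequence of rings $\fo$ along which $q\to\infty$; the
prime $p$ may vary. Identify two functions if they agree on almost all terms of
the sequence. The resulting classes form a vector space over $\QQ(q)$.

\begin{defn}
A \emph{test space} is a $\QQ(q)$-subspace $\cE$ which contains $1$ and is
\emph{closed under rounding}: if $H$ is integer-valued and $H=G+O(1/q)$ for some
$G\in\cE$, then $H\in\cE$.
\end{defn}

\begin{lemma}\label{lem:spaces}
\quad
\begin{enumerate}
\item For any sequence, $\QQ(q)$ is a test space. Its integer-valued members are
polynomials.
\item Fix $p$ and consider the sequence with $q=p^f$ for $f=1,2,\dotsc$. Let
$\Omega\subset\bar\QQ^\times$ contain $1$ and be stable under Galois conjugation
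and under multiplication by $p^{\pm1}$. Then the rational-valued functions of the
form $D(q)^{-1}\sum_{\omega\in\Omega}c_\omega\omega^f$, with a finite sum and
$0\ne D\in\QQ[T]$, form a test space $\cE_\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ and $G$ be as in the definition.

(1) We have $G=P(q)+O(1/q)$ for some $P\in\QQ[T]$. The numbers $H-P(q)$ have
bounded denominators and tend to zero, so they eventually vanish.

(2) Expanding $1/D(q)$ in powers of $1/q$, we obtain
$H=\sum_{\omega\in\Omega}c'_\omega\omega^f+O(p^{-f})$ with a finite sum.
Thus $\sum_fH(f)T^f$ is meromorphic for $|T|<p$, and its poles there are simple
and lie in $\Omega^{-1}$. By Borel's theorem \cite{Bor94}, a power series with
integer coefficients which is meromorphic on a disc of radius greater than $1$ is
rational. By Fatou's lemma \cite[Ch.~I]{Sal63}, its reduced denominator lies in
$1+T\ZZ[T]$. Each irreducible factor of the denominator therefore has a root with
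$|T|\le1$. Consequently, that factor is simple and all its roots lie in
$\Omega^{-1}$. Hence $H\in\cE_\Omega$.
\end{proof}

\begin{defn}
A test space is \emph{$n$-complete} if $p\nmid n$ along its sequence and it
contains $A(n,e)$ for all $e$. A function is \emph{visible} if there is an $n_0$
such that it belongs to every $n$-complete test space with $n\ge n_0$.
\end{defn}

Visible functions form a vector space over $\QQ(q)$.

\begin{thm}\label{thm:visible}
For every scheme $X$ of finite type over $\ZZ$, the function $\#X(k)$ is visible.
\end{thm}

The proof occupies \S\S\ref{s:one}--\ref{s:config}. We first derive the results
stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Expand $W$ in powers of $Y$. By \eqref{eq:A}, the space $\QQ(q)$ is
$n$-complete for the sequence of rings $\ZZ_p$ with $p\in\mathcal P$ and
$p\nmid 2n$. It therefore contains $\#X(\FF_p)$.

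(2) Let $\Omega$ consist of the numbers $p^j\omega$ in the statement. Then
$\cE_\Omega$ is $n$-complete, so
$D(p^f)\,\#X(\FF_{p^f})=\sum_{\omega\in\Omega}c_\omega\omega^f$ for some $D\ne0$
and all large $f$. Distinct exponential sequences are linearly independent, and
multiplication by $D(p^f)$ is injective on the span of the sequences
$(p^j\omega)^f$, $j\in\ZZ$, for each fixed $\omega$. So all Frobenius eigenvalues
of $X$ lie in $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $X$ be a model of an elliptic curve over $\QQ$ without complex multiplication
and put $a_p=p+1-\#X(\FF_p)$. If the set of primes in question is infinite, then
$a_p$ is a polynomial in $p$ on almost all of it. This polynomial is constant by
Hasse's bound. By Serre \cite[\S 8]{Ser81}, the primes at which $a_p$ takes a
given value have density zero.
\end{proof}

\subsection{Isolating a pole}

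Let $\Phi_m$ be the $m$th cyclotomic polynomial. Call $M$ \emph{$m$-regular} if
$m\nmid id_Q$ for all $Q$ and all $1\le i\le\mu_Q$. If $M$ is not $m$-regular,
then $d_Q\mu_Q\ge m$ for some $Q$.

\begin{lemma}\label{lem:extract}
Let $F$ be a function and $0\ne D_0\in\ZZ[T]$. Suppose that $D_0(q)F$ is
integer-valued and $O(q^d)$. Let $m\ge2$ satisfy $\deg\Phi_m>d$. Let $R$ be a
function each of whose values is a finite sum of numbers $\kappa(M)^{-1}$ for
$m$-regular objects $M$ of a fixed rank $\nu$. If a test space $\cE$ contains
$F/\kappa_m+R$, then it contains $F$.
\end{lemma}
\begin{proof}
The product of $R$ with $\prod_{j\le\nu,\,m\nmid j}(q^j-1)^\nu$ is
integer-valued. Multiplying the given element of $\cE$ by $\kappa_m/\Phi_m(q)$,
we obtain
\[
G=F/\Phi_m(q)+R_1\in\cE,
\]
where $D(q)R_1$ is integer-valued for some $D\in\ZZ[T]$ coprime to $\Phi_m$.
Choose a multiple $B$ of $D$ in $\ZZ[T]$ of the form $B=N+\Phi_mB'$, with
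$0\ne N\in\ZZ$ and $B'\in\ZZ[T]$. Evaluating all polynomials at $q$, we have
\[
BD_0G=\frac{ND_0F}{\Phi_m}+H,\qquad H=B'D_0F+BD_0R_1.
\]
The function $H$ is integer-valued and the fraction is $O(1/q)$.
Hence $H\in\cE$, and so $F\in\cE$.
\end{proof}

We will apply the lemma to sums $F$ of $O(q^{c})$ terms $\kappa(M)^{-1}$, where
$c$ and $\rho=\rk M$ are fixed. For such $F$, the hypothesis holds for all large
$m$ with $D_0=\prod_{j\le\rho}(T^j-1)^\rho$.

\section{Probes of rank one}\label{s:one}

We show that the joint distribution of the distances from an object to several
scalars is visible.

The \emph{disc} of $\alpha\in K/\fo$ is $\alpha+p^{-1}\fo/\fo$. An object $(L,x)$
is \emph{shallow at $\alpha$} if $x=\alpha+p^{-1}y$ with $y\in\End(L/pL)$.
Such objects are classified by similarity classes of matrices over $k$.

\begin{lemma}\label{lem:shallow}
Suppose that no non-zero direct summand of $M$ is shallow at $\alpha$. Then
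$\delta(G,M)=\rk(G)\,\delta(\alpha,M)$ for every $G$ that is shallow at $\alpha$.
\end{lemma}
\begin{proof}
We may assume that $\alpha=0$. Let $M=(L,x)$ and $G=(L_G,p^{-1}y)$, and let bars
denote reduction modulo $p$. Put $L_1=\{v\in L:pxv\in L\}$ and
\[
\cR=\{(\bar v,\overline{pxv}):v\in L_1\}\subset\bar L\oplus\bar L,
\]
with projections $\pi_1,\pi_2\colon\cR\to\bar L$. A map $L_G\to L$ is a morphism
if and only if it takes values in $L_1$ and the induced map
$h\colon\bar L_G\to\cR$ satisfies $\pi_2h=\pi_1hy$. Hence
\[
\delta(G,M)=\rk(G)\operatorname{length}(L/L_1)
+\operatorname{rank}(h\mapsto\pi_2h-\pi_1hy).
\]
If the cokernel of $\pi_2-T\pi_1\colon\cR[T]\to\bar L[T]$ is a free
$k[T]$-module, then the last term is $\rk(G)$ times a number independent of $G$,
and the lemma follows.

Suppose that the cokernel has torsion. By Kronecker's normal form, the pencil has
a non-zero direct summand $(\cR_0,U)$ with $\pi_1\colon\cR_0\to U$ bijective.
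Take $G$ with $\bar L_G=U$ and $y=\pi_2\pi_1^{-1}$. By the description above, the
inclusion $U\to\bar L$ lifts to a morphism $a\colon G\to M$.
Let $b_0\colon L\to L_G$ lift the projection $\bar L\to U$. The map
$b_0x-p^{-1}yb_0\colon L\to L_G\otimes K/\fo$ vanishes on $L_1$, which is the
kernel of $px\colon L\to L\otimes K/\fo$. As $K/\fo$ is injective, this map equals
$b'px$ for some $b'\in\Hom(L,L_G)$. Then $b=b_0-pb'$ is a morphism $M\to G$ with
$ba\equiv1\pmod p$. So $G$ is a summand of $M$, a contradiction.
\end{proof}

For $r\ge1$, let $\cA_r$ be the set of tuples
$\bm\alpha=(\alpha_1,\dotsc,\alpha_r)$ in $K/\fo$ with $\alpha_1=0$ and
$\delta(\alpha_i,\alpha_j)=2$ for $i\ne j$. Thus
$\#\cA_r=\prod_{i=1}^{r-1}q(q-i)$. Given $\bm\alpha$, an object is \emph{clean}
if none of its non-zero summands is shallow at any $\alpha_i$.
For non-negative integers $\rho$, $e$, and $\bm b=(b_1,\dotsc,b_r)$, define
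\[
S_r(\rho,\bm b,e)=\sum_{\bm\alpha\in\cA_r}\sum_M\kappa(M)^{-1},
\]
where $M$ runs over the clean objects of rank $\rho$ with
$\delta(\alpha_i,M)=b_i$ for all $i$ and $\delta(M,M)=e$.
Such an $M$ has level at most $b_1$, so there are $O(q^{2r+\rho^2b_1})$ terms.

\begin{prop}\label{prop:one}
Each $S_r(\rho,\bm b,e)$ is visible.
\end{prop}
\begin{proof}
We use induction on $r$ and then on $\rho$. Let $m$ be large in terms of $r$,
$\rho$, $\bm b$, and $e$. Put
\[
S=\begin{cases}
A(m+\rho,\,2mb_1+e),&\text{if }r=1,\\
S_{r-1}\bigl(m+\rho,\,(2m+b_1,\dotsc,2m+b_{r-1}),\,2mb_r+e\bigr),&\text{if }r>1.
\end{cases}
\]
We claim that
\begin{equation}\label{eq:split}
S=S_r(\rho,\bm b,e)/\kappa_m+S'+R,
\end{equation}
where $R$ is as in Lemma~\ref{lem:extract} and $S'$ is a $\QQ(q)$-linear
combination of sums $S_r(\rho',\bm b',e')$ with $\rho'<\rho$, drawn from a finite
list that does not depend on $m$. Given this, the proposition follows from
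Lemma~\ref{lem:extract}. For $r>1$, we fix one large $m$. For $r=1$ and an
$n$-complete test space, we take $m=n-\rho$.

Let $R$ collect the $m$-regular terms of $S$, and let $M$ be any other term.
Then $M$ has a summand $Q^\mu$ with $Q$ indecomposable and $d\mu\ge m$, where
$d=d_Q$. Since $\rk M<2m$, Lemma~\ref{lem:field} gives $\rk Q=d$. If $d\ge2$, then
\[
\delta(M,M)\ge\mu^2(d^2-d)\ge m^2/2>2mb_r+e,
\]
which is false. Hence the terms outside $R$ are exactly those with a summand
$\beta^m$ for some $\beta\in K/\fo$, and $\beta$ is unique. If $r=1$, we choose
the twist of $M$ with $\beta=0$.

Write $M=G\oplus M_0$, where $G$ is shallow at $\beta$ and no non-zero summand of
$M_0$ is. Let $\rk G=m+t$, so that $0\le t\le\rho$. We have
$\kappa(M)=\kappa(G)\kappa(M_0)$ and, by Lemma~\ref{lem:shallow},
\begin{equation}\label{eq:energy}
2mb_r+e=\delta(G,G)+2(m+t)\,\delta(\beta,M_0)+\delta(M_0,M_0).
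\end{equation}
Therefore $\delta(\beta,M_0)\le b_r$, and so $\delta(M_0,M_0)\le\rho^2b_r$.

Let $i<r$. Since $M$ is clean, $\beta$ is not in the disc of $\alpha_i$. Thus
$\delta(\alpha_i,\beta)\ge2$ and
\[
2m+b_i=(m+t)\,\delta(\alpha_i,\beta)+\delta(\alpha_i,M_0).
\]
This forces $\delta(\alpha_i,\beta)=2$ and $\delta(\alpha_i,M_0)=b_i-2t$.
So $(\alpha_1,\dotsc,\alpha_{r-1},\beta)\in\cA_r$, and $M_0$ is clean for this
tuple. Conversely, every choice of such a tuple, of $M_0$, and of $G$ containing
$\beta^m$ as a summand gives a term of $S$, provided that the numerical
conditions hold.

If $t=0$, then $G=\beta^m$, and \eqref{eq:energy} says that
$\delta(\beta,M_0)=b_r$ and $\delta(M_0,M_0)=e$. These terms add up to
$S_r(\rho,\bm b,e)/\kappa_m$.

For $t>0$, group the terms according to $t$, $\delta(\beta,M_0)$, and
$\delta(M_0,M_0)$. Each group contributes a sum $S_r(\rho-t,\bm b',e')$ multiplied
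by $\sum_G\kappa(G)^{-1}$. The latter sum runs over the similarity classes in
$\Mat_{m+t}(k)$ with a given centraliser dimension and with at least $m$
nilpotent Jordan blocks of size one. By the theory of the rational canonical
form, it is a rational function of $q$. This proves~\eqref{eq:split}.
\end{proof}

\section{Probes of rank two}\label{s:two}

We now use the probes of rank one to restrict attention to a manageable class of
objects. Within this class, we repeat the argument of \S\ref{s:one}.

Let $r\ge2$ and $\bm\alpha\in\cA_r$, and choose representatives $\alpha_i\in K$.
We assume that $q$ exceeds three times the rank of each object considered.

\subsection{Confined objects}

\begin{defn}
Let $\bm\rho=(\rho_1,\dotsc,\rho_r)$ be non-negative integers with sum $\rho$.
An object $M$ of rank $\rho$ is \emph{confined of mass $\bm\rho$} if, for each
$i$, we have $\delta(\beta,M)=2\rho-\rho_i$ for all but at most $\rho$ points
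$\beta$ of the disc of $\alpha_i$.
\end{defn}

By Lemma~\ref{lem:shallow}, for clean $M$ this just means that
$\delta(\alpha_i,M)=2\rho-\rho_i$ for all $i$.

\begin{lemma}\label{lem:confined}
Let $M=(L,x)$ and choose any representative $x\in\End(L\otimes K)$. Then $M$ is
confined of mass $\bm\rho$ if and only if the following hold.
\begin{enumerate}
\item $L\otimes K=V_1\oplus\dotsb\oplus V_r$ with $\dim V_i=\rho_i$, and $x$ acts
on $V_i$ as $\alpha_i+p^{-1}y_i$, where $y_i\in\End(V_i)$ has integral
eigenvalues.
\item The ring $\cO=\prod_i\fo[y_i]$ satisfies $p\cO\subset\End(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\lev$ for the negative of the valuation on $\bar K$. Call
$\beta=\alpha_i+p^{-1}b$ with $b\in\fo$ \emph{generic} if
$\lev(\lambda-\beta)\ge1$ for all eigenvalues $\lambda$ of $x$. This excludes at
most $\rho$ residue classes of $b$. For generic $\beta$, the elementary divisor
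theorem gives
\begin{equation}\label{eq:det}
\delta(\beta,M)\ge\lev\det(x-\beta)
=\sum_\lambda\max\bigl(1,\lev(\lambda-\alpha_i)\bigr),
\end{equation}
with equality if and only if $(x-\beta)^{-1}\in\End(L)$.
If (1) holds, then the right-hand side is $2\dim(L\otimes K)-\dim V_i$. In that
case, moreover, $p^{-1}(x-\beta)^{-1}$ lies in $\cO$ and is congruent modulo
$p\cO$ to the element $(y_i-b)^{-1}$ of the factor $\fo[y_i]$.
Hence (1) and (2) imply that $M$ is confined.

Conversely, let $M$ be confined. Each disc contains more than $\rho$ generic
points with $\delta(\beta,M)=2\rho-\rho_i$. Choose one in each disc and add up the
inequalities \eqref{eq:det}. The left-hand sides sum to $(2r-1)\rho$. Each
$\lambda$ contributes at least $2r-1$ on the right, with equality only if
$\lev(\lambda-\alpha_i)\le1$ for some $i$. So this holds for every $\lambda$, and
\eqref{eq:det} is an equality for all the points under consideration. This proves
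(1) and shows that $(x-\beta)^{-1}\in\End(L)$ for these points.

By partial fractions, the elements $(y_i-b)^{-1}$ for $\rho$ distinct residues $b$
span $\fo[y_i]/p\fo[y_i]$. By Nakayama's lemma, the elements $(x-\beta)^{-1}$
span $p\cO$, which proves~(2).
\end{proof}

By taking block diagonal representatives, we see that direct sums and summands of
confined objects are confined and that masses add. Since $x\in p^{-2}\cO$,
confined objects have level at most $3$.

\subsection{Links}

For $i\ne j$, a \emph{link of type $\{i,j\}$} is an object isomorphic to
\begin{equation}\label{eq:link}
P=\left(\fo^2,\begin{bmatrix}\beta&0\\p^{-3}&\beta'\end{bmatrix}\right),
\qquad\beta\in\alpha_i+p^{-1}\fo,\quad\beta'\in\alpha_j+p^{-1}\fo.
\end{equation}
The matrix $p^3x$ is cyclic and nilpotent modulo $p$. Hence
$\End(P)=\fo[p^3x]+p^3\Mat_2(\fo)$, so that $P$ is indecomposable, $d_P=1$, and
$\delta(P,P)=6$. The isomorphism class of $P$ is determined by the characteristic
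polynomial of $p^3x$ modulo $p^3$, that is, by $\beta+\beta'$ modulo $\fo$.
So there are exactly $q$ links of each type. By Lemma~\ref{lem:confined}, $P$ is
confined of mass $\bm e_i+\bm e_j$, where $\bm e_i$ is the $i$th unit vector.
It is also clean.

\begin{lemma}\label{lem:links}
Let $Q$ be clean, confined, and indecomposable, and let $d=d_Q$. Then the mass of
$Q$ is $d\bm u$ for an integer vector $\bm u$ with $\sum u_i\ge2$.
If $\bm u=\bm e_i+\bm e_j$ with $i\neq j$, then
$\delta(Q,Q)\ge7d^2-d$, and $Q$ is a link if $d=1$.
\end{lemma}
\begin{proof}
Let $Q=(L,x)$. The ring $\End(Q)$ contains the unramified extension $\fo_d$ of
$\fo$ of degree $d$. Averaging over the roots of unity in $\fo_d$ of order prime
to $p$, we may choose an $\fo_d$-linear representative $x$. The $V_i$ are then
vector spaces over $\fo_d\otimes K$, so the mass is divisible by $d$.
If $\bm u=\bm e_i$, then $y_i\in\fo_d$ and $Q$ is shallow at $\alpha_i$, which is
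excluded.

Let $\bm u=\bm e_i+\bm e_j$. Then $y_i,y_j\in\fo_d$. The lattice $L$ is stable
under $p$ times the projections onto $V_i$ and $V_j$, but not under the
projections themselves. In suitable coordinates, therefore,
$L=\{(v,v')\in\fo_d^2:v\equiv v'\bmod p\}$. In a basis $(1,1)$, $(0,pw)$ with a
suitable unit $w$, the map $x$ takes the form \eqref{eq:link} with entries in
$\fo_d\otimes K$. For $d=1$, this shows that $Q$ is a link.

In general, the centraliser of $p^3x$ in $\End(L/pL)$ is isomorphic to
$\Mat_d(k[\varepsilon])$ with $\varepsilon^2=0$, and has codimension $2d^2$.
So $\End(L)/\End(Q)$ has $2d^2$ cyclic summands of length $3$. The total number of
its non-zero cyclic summands is the codimension of the image $\bar E$ of $\End(Q)$
in $\End(L/pL)$. Now $\bar E\subset\Mat_d(k[\varepsilon])$, and its image in
$\Mat_d(k)$ is a field of degree $d$, as in Lemma~\ref{lem:field}.
Hence $\dim\bar E\le d^2+d$ and
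$\delta(Q,Q)\ge6d^2+(2d^2-d^2-d)$.
\end{proof}

Let $\Gamma$ be a set of two-element subsets of $\{1,\dotsc,r\}$.
A \emph{$\Gamma$-sum} is a function
\[
\sum_{\bm\alpha\in\cA_r}\ \sum_{(P_\gamma)_{\gamma\in\Gamma}}\ \sum_M\kappa(M)^{-1}
\]
of the following kind. Each $P_\gamma$ runs over links of type $\gamma$, and $M$
runs over clean confined objects with no summand isomorphic to any $P_\gamma$.
The mass of $M$ is prescribed, and so are all the distances
$\delta(P_\gamma,P_{\gamma'})$, $\delta(P_\gamma,M)$, and $\delta(M,M)$.

\begin{prop}\label{prop:two}
Every $\Gamma$-sum is visible.
\end{prop}
\begin{proof}
We use induction on $\#\Gamma$ and then on the prescribed rank $\rho$ of $M$.
The case $\Gamma=\emptyset$ is contained in Proposition~\ref{prop:one}.

Let $F$ be a $\Gamma$-sum with mass $\bm\rho$, and let $\gamma=\{i,j\}\in\Gamma$.
Let $m$ be large. Let $S$ be the $(\Gamma\setminus\{\gamma\})$-sum whose data are
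those obtained from the data of $F$ by replacing $M$ with $P_\gamma^m\oplus M$.
Thus the mass is $\bm\rho+m(\bm e_i+\bm e_j)$, and the prescribed distances
involving the new object are
\begin{equation}\label{eq:decode}
m\,\delta(P_{\gamma'},P_\gamma)+\delta(P_{\gamma'},M)
\quad\text{and}\quad
6m^2+2m\,\delta(P_\gamma,M)+\delta(M,M).
\end{equation}
By induction, $S$ is visible.

Consider a term of $S$ which is not $m$-regular. It has a summand $Q^\mu$ with $Q$
indecomposable of mass $d\bm u$ and $d\mu\ge m>\rho$, where $d=d_Q$. Comparing
masses and using Lemma~\ref{lem:links}, we get $\bm u=\bm e_i+\bm e_j$.
If $d\ge2$, then $\delta(Q^\mu,Q^\mu)\ge\frac{13}2m^2$, contradicting
\eqref{eq:decode}. So these terms are exactly those of the form
$P^{m+t}\oplus M_0$, where $P$ is a uniquely determined link of type $\gamma$,
where $t\ge0$, and where $P$ is not a summand of $M_0$.

The weight of such a term is $\kappa_{m+t}^{-1}\kappa(M_0)^{-1}$, and
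$\rk M_0=\rho-2t$. All distances among $P$, $M_0$, and the $P_{\gamma'}$ are
bounded independently of $m$, since these objects have level at most $3$.
For $t=0$, they are therefore determined by \eqref{eq:decode}, and the terms add
up to $F/\kappa_m$. The terms with $t>0$ add up to a $\QQ(q)$-linear combination
of $\Gamma$-sums of smaller rank. Lemma~\ref{lem:extract} completes the proof.
\end{proof}

\section{Plane configurations}\label{s:config}

It remains to express $\#X(k)$ in terms of $\Gamma$-sums. We first interpret
distances to links geometrically.

\subsection{Overlaps}

Let $M=(L,x)$ be confined of mass $\bm\rho$ and rank $\rho$, and choose a
representative $x$. With notation as in Lemma~\ref{lem:confined}, put
$\tilde L=\cO L$. Then $\tilde L=\bigoplus\tilde L_i$ for lattices
$\tilde L_i\subset V_i$, and $p\tilde L\subset L\subset\tilde L$. Put
\[
\bar V_i=\tilde L_i/p\tilde L_i,\qquad
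W=L/p\tilde L\subset\bar V_1\oplus\dotsb\oplus\bar V_r.
\]
This passage from lattices to subspaces is standard in the theory of B\"ackstr\"om
orders~\cite{RR79}. For $i\ne j$, define
\[
a_{ij}=\dim\bigl(W\cap(\bar V_i\oplus\bar V_j)\bigr),\qquad
b_{ij}=\dim\bigl(W^\perp\cap(\bar V_i^*\oplus\bar V_j^*)\bigr).
\]
Replacing $W$ by its annihilator $W^\perp$ interchanges these two numbers.
The \emph{overlap} of $M$ with a link $P$ is $\theta(P,M)=4\rho-\delta(P,M)$.

\begin{lemma}\label{lem:overlap}
If $P$ is a link of type $\{i,j\}$, then
$\max(a_{ij},b_{ij})\le\theta(P,M)\le a_{ij}+b_{ij}$.
\end{lemma}
\begin{proof}
Let $P$ be as in \eqref{eq:link}. A morphism $P\to M$ is a pair $(v,v')\in L^2$
with $(x-\beta)v-p^{-3}v'\in L$ and $(x-\beta')v'\in L$. The first condition
determines $v'$ modulo $p^3L$. The second then says that $zv\in L$, where
$z=p^3(x-\beta)(x-\beta')$. Hence
\[
\delta(P,M)=3\rho+\operatorname{length}(L/Y),\qquad Y=\{v\in L:zv\in L\}.
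\]

Let $D=V_i\oplus V_j$ and let $D'$ be the sum of the other $V_h$. Let $L^D$ be the
projection of $L$ to $D$, and put $L_D=L\cap D$ and $L_{D'}=L\cap D'$.
The map $z$ preserves $\tilde L\cap D$, and it maps $p\tilde L\cap D'$ onto
$\tilde L\cap D'$. As $p\tilde L\subset L\subset\tilde L$, it follows that
\[
Y\subset L_D\oplus L_{D'},\qquad Y\cap D'=z^{-1}L_{D'},
\]
and that the projection of $Y$ to $D$ is $\{v\in L_D:zv\in L^D\}$.

The length of $L/Y$ is therefore a sum of three terms. The first is the length of
$L/(L_D\oplus L_{D'})\cong L^D/L_D$, which is $\dim D-a_{ij}-b_{ij}$. The second
is the length of $L_{D'}/z^{-1}L_{D'}$, which is $\dim D'$. The third is the rank
$w$ of the linear map
\[
L_D/(p\tilde L\cap D)\to(\tilde L\cap D)/L^D
\]
induced by $z$, between spaces of dimensions $a_{ij}$ and $b_{ij}$.
Thus $\theta(P,M)=a_{ij}+b_{ij}-w$ with $0\le w\le\min(a_{ij},b_{ij})$.
\end{proof}

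\subsection{Von Staudt's constructions}

A \emph{pattern} consists of finite sets of points and lines together with
conditions of three kinds: a point lies on a line, a point does not lie on a line,
or two points are distinct. A \emph{realisation} assigns points and lines of a
projective space to them, subject to these conditions only.

\begin{lemma}\label{lem:staudt}
Let $X$ be an affine scheme of finite type over $\ZZ$. There is a pattern, with
$l$ lines say, having the following properties.
\begin{enumerate}
\item The graph of prescribed incidences is connected. Each line is prescribed to
contain three points which are prescribed to be pairwise distinct.
\item Every realisation spans a plane.
\item The number of realisations in $\mathbf P^2(k)$ is
$\#\PGL_3(k)\cdot(q-1)^l\cdot\#X(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
After introducing auxiliary variables, $X$ is defined by equations $t_a+t_b=t_c$
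and $t_at_b=t_c$ in $t_0=0$, $t_1=1$, and variables $t_2,t_3,\dotsc$.
Each line below is introduced as the join of two earlier points, which we
prescribe to be distinct.

Begin with points $O,A,B$, their three joins, and the condition $B\notin OA$.
Add a point $E$ on $OA$ distinct from $O$ and $A$, and a point $C$ on $AB$
distinct from $A$ and $B$. In the plane that they span, there are unique affine
coordinates such that $O=(0,0)$ and $E=(1,0)$, and such that $A$, $B$, and $C$ are
the points at infinity of slopes $0$, $\infty$, and $1$.

For each variable, add a point $X_a=(t_a,0)$ on $OA$ distinct from $A$, and let
$X_0=O$ and $X_1=E$. Add the points $Y_a=X_aC\cap OB=(0,-t_a)$.
For an equation $t_a+t_b=t_c$, add $Z=Y_aA\cap X_bB=(t_b,-t_a)$ and prescribe
$X_c\in ZC$. For an equation $t_at_b=t_c$, add $Z=EY_a\cap AB$, the point at
infinity of slope $t_a$, and prescribe $Y_c\in X_bZ$. Whatever the values of the
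variables, the points joined and the lines intersected are distinct, so each step
has a unique result. Finally, add to each line a point distinct from its two
defining points. There are $q-1$ choices for each such point.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:visible}}

By stratifying $X$, we may assume that it is affine. Take a pattern as in
Lemma~\ref{lem:staudt}. Assign three indices to each of its points and one index
to each of its lines, and add a final index $r$. Let $\rho_i=1$ for the indices of
points, $\rho_i=2$ for the indices of lines, and $\rho_r=0$. Put
$\rho=\sum\rho_i$. Let $\Gamma$ consist of the following pairs $\gamma$, each with
a target value $\theta_\gamma$.
\begin{itemize}
\item[(a)] The pairs $\{i,r\}$ for $i<r$, with $\theta_\gamma=0$.
\item[(b)] The pairs of indices belonging to the same point, with
$\theta_\gamma=1$.
\item[(c)] For each condition of the pattern, the pair formed by the first indices
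of the two items involved. Here $\theta_\gamma=1$ for an incidence, and
$\theta_\gamma=0$ otherwise.
\end{itemize}
Fix $\bm\alpha\in\cA_r$ and links $P_\gamma$ for $\gamma\in\Gamma$. Call an object
\emph{good} if it is confined of mass $\bm\rho$ and has overlap $\theta_\gamma$
with $P_\gamma$ for all $\gamma\in\Gamma$.

\paragraph{The subspace of a good object.}
Let $M$ be good and choose any representative $x$. By (a) and
Lemma~\ref{lem:overlap}, $W$ meets each $\bar V_i$ trivially and projects onto it.
We may thus regard $\bar V_i^*$ as a subspace $U_i\subset W^*$. These subspaces
span $W^*$, and $b_{ij}=\dim(U_i\cap U_j)$.

Let $i,i',i''$ be the indices of a point. By (b), for each of the three pairs,
$W$ or $W^\perp$ contains a vector supported exactly on that pair.
A vector of $W$ supported on $\{i,i'\}$ is not annihilated by a functional
supported on $\{i,i''\}$. Hence either $(a_\gamma,b_\gamma)=(0,1)$ for all three
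pairs, or $(a_\gamma,b_\gamma)=(1,0)$ for all three. We say that the point is of
the \emph{first} or the \emph{second kind}, respectively.

For a point of the first kind, $U_i=U_{i'}=U_{i''}$. If $j$ is an index not
belonging to it, then a vector of $W$ supported on $\{i,j\}$ vanishes at $i'$,
hence at $i$, and so is zero. Thus $a_{ij}=0$, and the overlap of $M$ with any
link of type $\{i,j\}$ is $\dim(U_i\cap U_j)$. The dual statements hold for points
of the second kind.

Let $j$ be the index of a line. Among its three pairwise distinct points, two are
of the same kind; by duality, suppose that it is the first. Then the corresponding
subspaces $U_{i_1}$ and $U_{i_2}$ are distinct and span $U_j$. If a point of the
second kind with first index $i$ were prescribed to lie on this line, then $W$
would contain a vector supported on $\{i,j\}$ and non-zero at $j$. This is
impossible, since the vector vanishes at $i_1$ and $i_2$. So all points prescribed
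to lie on a given line are of the same kind. By connectedness, all points are of
the same kind.

If this is the first kind, then the $U_i$ form a realisation of the pattern which
spans $\mathbf P(W^*)$, and so $\dim W=3$. Call a subspace of
$\bigoplus k^{\rho_i}$ \emph{admissible} if it, or its annihilator, is
three-dimensional and gives a realisation in this way. We have shown that $W$ is
admissible.

Conversely, suppose that $W$ is admissible. Every point has three indices, so in
the first case $a_\gamma=0$ and $b_\gamma=\theta_\gamma$ for all
$\gamma\in\Gamma$. In the dual case, the two roles are reversed.
By Lemma~\ref{lem:overlap}, $M$ is good. In particular, being good does not depend
on the choice of the links.

A good object is clean and has no summand isomorphic to any $P_\gamma$. Indeed,
take a block diagonal representative. A summand shallow at $\alpha_i$ would give
$W\cap\bar V_i\ne0$, and a link of type $\gamma$ would make both $a_\gamma$ and
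$b_\gamma$ positive.

\paragraph{Counting good objects.}
Up to duality, an admissible subspace is the same as a realisation in
$\mathbf P^2(k)$ together with a basis of each $U_i$, modulo the free action of
$\GL_3(k)$. By Lemma~\ref{lem:staudt}, the number of admissible subspaces is
\[
N=2(q-1)^{l-1}\,\#X(k)\prod_i\#\GL_{\rho_i}(k).
\]

Let $\cX\subset\Mat_\rho(K)$ be the set of $x$ for which $(\fo^\rho,x)$ is good.
Given $x\in\cX$, choose $g\in\GL_\rho(K)$ mapping each $\tilde L_i$ onto
$\fo^{\rho_i}$. Then $g$ is unique up to $\prod\GL_{\rho_i}(\fo)$, the lattice
$g\fo^\rho$ is the preimage in $\fo^\rho$ of an admissible subspace, and
\[
y=gxg^{-1}\in\bigoplus_i\bigl(\alpha_i+p^{-1}\Mat_{\rho_i}(\fo)\bigr).
\]
Conversely, every pair $(g,y)$ with the last two properties arises from an element
of $\cX$, by Lemma~\ref{lem:confined} and the preceding paragraphs.

Normalise Haar measures so that $\Mat_\rho(\fo)$ has volume $1$ and
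$\GL_\rho(\fo)$ has volume $\kappa_\rho$, and put $\sigma=\sum\rho_i^2$.
The elements $g$ fill $N$ cosets of $\GL_\rho(\fo)$, and the elements $y$ form a
set of volume $q^\sigma$. The Jacobian of $(g,y)\mapsto g^{-1}yg$ is the absolute
value of the determinant of $\operatorname{ad}y$ on the off-diagonal blocks, which
is $q^{2(\rho^2-\sigma)}$. Hence
\[
\operatorname{vol}(\cX)
=\frac{N\kappa_\rho}{\prod_i\kappa_{\rho_i}}\;q^{2\rho^2-\sigma}.
\]
This volume is the number of good elements of $\Mat_\rho(K/\fo)$.
By \eqref{eq:orbit},
\[
\sum_{M\text{ good}}q^{\delta(M,M)}\kappa(M)^{-1}
=2q^{2\rho^2}(q-1)^{l-1}\,\#X(k).
\]

Now sum over all $\bm\alpha\in\cA_r$ and all $q^{\#\Gamma}$ choices of links.
On the left, group the terms according to the bounded quantities $\delta(M,M)$ and
$\delta(P_\gamma,P_{\gamma'})$. The result is a $\ZZ[q]$-linear combination of
$\Gamma$-sums, which is visible by Proposition~\ref{prop:two}. On the right, we
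obtain $\#X(k)$ multiplied by a non-zero polynomial in $q$.
Hence $\#X(k)$ is visible. \qed

\section{Open questions}\label{s:questions}

Each probe in our proof has a multiplicity much larger than everything that
follows it. We therefore learn nothing about small ranks.

\begin{question}
What is the least $n$ for which the functions $\zeta_{\SL_n^1(\ZZ_p)}(s)$ are not
finitely uniform?
\end{question}

Objects equipped with a symmetric or alternating form also have a Krull--Schmidt
theory. However, self-dual summands contribute further poles, which we have not
analysed.

\begin{question}
Does Theorem~\ref{thm:main} hold for orthogonal and symplectic Lie algebras?
\end{question}

Finally, our method depends on the poles of the weights $\kappa(M)^{-1}$ and on
keeping track of $\delta(M,M)$. Neither is available when one merely counts
isomorphism classes of objects.

\begin{question}
Are there $n$ and $\ell$ such that the number of similarity classes in
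$\Mat_n(\ZZ/p^\ell\ZZ)$ is not given by finitely many polynomials in $p$?
\end{question}

\end{document}
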